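\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\dt}{\partial_t}
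\newcommand{\les}{\lesssim}
\newcommand{\ft}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\cj}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Density of smooth solutions for the cubic NLS]
{Smooth solutions of the cubic nonlinear Schr\"odinger equation on high-dimensional tori approximate every path of constant mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing and defocusing cubic nonlinear Schr\"odinger equations on $\T^d$, $d\ge 10$. For $s=0$ and for all sufficiently small $s>0$, we prove that the closure of the set of smooth solutions in $C([0,T];H^s)$ consists of all paths of constant mass. In particular, the solution map is discontinuous in $L^2$ at every nonzero initial condition, even as a map into distributions.
\end{abstract}

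\maketitle

\section{Introduction}

This paper concerns the periodic cubic nonlinear Schr\"odinger equation (NLS):
\begin{equation}\label{NLS}
i\dt u+\Delta u=\s|u|^2u,\qquad (t,x)\in[0,T]\times\T^d,
\end{equation}
where $\T=\R/\Z$ and $\s=\pm1$. Smooth solutions conserve the mass $\|u(t)\|_{L^2}^2$. The scaling critical regularity is $s_{\rm crit}=\frac d2-1$, and \eqref{NLS} is locally well-posed in $H^s$ for $s>\max(s_{\rm crit},0)$; see \cite{Bo,BD}.

Below $s_{\rm crit}$, ill-posedness is usually established through norm inflation, following Christ--Colliander--Tao \cite{CCT1}. For negative $s$, see \cite{CK,Ki}. Oh \cite{Oh} proved that norm inflation occurs near \emph{every} initial condition when $s<0$ and $d\ge2$. For $0<s<s_{\rm crit}$, norm inflation and loss of regularity come from concentrating profiles, which can also be placed near general data \cite{CCT1,AC,CaG,CG}.

These results leave two questions. The first concerns $s=0$. There, as noted in \cite{Oh}, mass conservation excludes norm inflation, and the argument of \cite{CCT1} only disproves uniform continuity. Is the supercritical flow continuous in $L^2$ at smooth data? Secondly, norm inflation for $s>0$ says that a small amount of mass moves to high frequencies. This is compatible with the solution staying close in $L^2$ to the unperturbed one. Indeed, smooth solutions of the defocusing equation are stable in the energy space in every dimension \cite{St}. Does an approximate knowledge of the data in a supercritical space $H^s$, $s\ge0$, still determine the solution in some weak sense?

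We show that in high dimensions it determines nothing except the mass.

\begin{theorem}\label{THM:1}
Let $d\ge10$ and $\s=\pm1$. There exists $s_0=s_0(d)>0$ with the following property. Let $0\le s<s_0$ and $T>0$, and let $g\in C([0,T];H^s(\T^d))$ be any path such that $\|g(t)\|_{L^2}$ is constant. Then, for every $\eps>0$, there is a smooth solution $u$ to \eqref{NLS} on $[0,T]$, with $u(0)$ a trigonometric polynomial, such that
\[
\sup_{0\le t\le T}\|u(t)-g(t)\|_{H^s}<\eps .
\]
\end{theorem}

The condition on $g$ is clearly necessary. Since any two functions of equal mass are joined by such a path, we obtain the following.

\begin{corollary}\label{COR:1}
Let $(s,d)$ be as in Theorem \ref{THM:1}, let $T>0$, and let $u_0,u_1\in H^s$ have the same mass. Then there are smooth solutions $u^n$ with $u^n(0)\to u_0$ and $u^n(T)\to u_1$ in $H^s$. In particular, the map $u(0)\mapsto u(T)$, from $H^s$ to $\D'(\T^d)$, has no limit at any $u_0\ne0$.
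\end{corollary}

For $0<s<s_0$, this contains norm inflation at every initial condition. It also shows that a continuous functional on $H^s$ which is conserved, or merely monotone, along smooth solutions is a function of the mass.

The same behavior occurs if the data are regularized in a fixed way. Sun--Tzvetkov \cite{ST} and Camps--Gassot \cite{CaG} found residual sets of data whose regularizations exhibit norm inflation. Here, the regularizations of a single generic function exhibit every behavior allowed by mass conservation.

\begin{corollary}\label{COR:2}
Let $(s,d)$ be as in Theorem \ref{THM:1} and let $T>0$. For a residual set of $u_0\in H^s$, every path $g\in C([0,T];H^s)$ of constant mass with $g(0)=u_0$ is the limit, along a subsequence, of the solutions with Fourier truncated data $P_{\le n}u_0$.
\end{corollary}

Let us describe the proof. In negative regularity, discontinuity into distributions was obtained in \cite{CCT2,Mo} from perturbations $w$ of non-negligible mass, which act through the potential $2|w|^2$. In our setting this potential tends to zero in $L^1$. We use instead the mean of $|w|^2w$, which can be large when $w$ is a concentrated eigenfunction of small mass.

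The main step (Proposition \ref{PROP:1}) shows that an $H^s$-small perturbation can change the linear frequency of one Fourier mode by a prescribed amount, while leaving the rest of the equation intact. The perturbation is built from an eigenfunction on $\T^9$. Its self-interaction is much faster than its effect on the solution, so we need it to be nonlinearly stable. We obtain stability from a nondegenerate local maximizer of the $L^4$-norm in an eigenspace (Proposition \ref{PROP:f}). Repeating the main step, we can redesign the dispersion relation on any finite set of frequencies. We then choose it so that further small waves are transported rigidly and steer the solution along $g$ (Proposition \ref{PROP:2}).

Several ingredients come from earlier work. Dilated sets of frequencies that are closed under resonances were used by Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT}. Lemma \ref{LEM:slow} is a version of the exponentially accurate slow manifolds of Neishtadt \cite{Ne} and MacKay \cite{Ma}. Proposition \ref{PROP:f} is a lattice analogue of a theorem of Christ--Shao \cite{CS} on the sphere, and its proof uses results of Bourgain--Demeter \cite{BD} and Magyar--Stein--Wainger \cite{MSW}. The last step is related to the control of Schr\"odinger equations by external potentials \cite{DN,BP}, although our potential is generated by the solution itself. In contrast with the constructions of non-unique generalized solutions in \cite{Ch,Pe}, all our solutions are classical.

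\begin{remark}
On $\T^n$, our normalized eigenfunction $f$ of frequency $N$ would have $\kappa=\int f^3\sim N^{(n-6)/2}$ and $S=\int f^4\sim N^{n-4}$. The argument needs $S\ll\kappa^4$, that is $n\ge9$, and it uses one more coordinate. This explains the assumption $d\ge10$. We obtain no result for $3\le d\le9$, or on $\R^d$.
\end{remark}

\begin{remark}
Our $s_0$ is very small, and we have not tried to optimize it. The conclusion of Theorem \ref{THM:1} is false for $s\ge\frac12$, since the conserved momentum is then continuous on $H^s$. We do not know whether it holds for all $s<\frac12$.
\end{remark}

\section{Preliminary analysis}

We write $e(t)=e^{2\pi it}$, $e_k(x)=e(k\cdot x)$, $D=\nabla/(2\pi i)$, $\langle f,g\rangle=\int f\cj g$, and $\|\cdot\|_p=\|\cdot\|_{L^p}$. The standard basis vectors are $\be_j$, and $P_Z$ is the projection onto the frequencies in $Z$. After rescaling time and amplitude, \eqref{NLS} becomes the case $\omega(k)=|k|^2$ of
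\begin{equation}\label{NLSw}
i\dt u=\omega(D)u+\s|u|^2u .
\end{equation}
The time $T$ is fixed, and constants may depend on it.

\subsection{Approximate solutions}

We call $\omega:\Z^d\to\R$ a \emph{symbol} if $\omega(k)=|k|^2$ outside a finite set. For $\tau\ge0$, let $\A_\tau$ be the Banach algebra with norm $\sum_ke^{\tau|k|}|\ft u(k)|$. Equation \eqref{NLSw} is locally well-posed in each $\A_\tau$. Let $\Sol_\omega$ be the set of its solutions in $C([0,T];\A_0)$ whose data are trigonometric polynomials. We write $\Sol$ for this set when $\omega(k)=|k|^2$.

\begin{lemma}\label{LEM:stab}
\textup{(i)} Each $u\in\Sol_\omega$ belongs to $C([0,T];\A_\tau)$ for some $\tau>0$, and hence is smooth.

\textup{(ii)} Suppose that $\wt u(0)$ is a trigonometric polynomial, that $\|\wt u(t)\|_{\A_0}\le R$ with $R\ge1$, and that $\wt u$ solves \eqref{NLSw} on $[0,T]$ with an error at most $\eta$ in $\A_0$. If $e^{CR^2}\eta\le1$, then there is $u\in\Sol_\omega$ with $u(0)=\wt u(0)$ and
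\[
\|u(t)-\wt u(t)\|_{\A_0}\le e^{CR^2}\eta,\qquad \|u(t)\|_{H^1}\le e^{CR^2}\|u(0)\|_{H^1}.
\]
The constant $C$ does not depend on $\omega$.
\end{lemma}

\begin{proof}
Set $y=\|u\|_{\A_\tau}-\|u\|_{\A_0}$. Duhamel's formula gives
\[
y(t)\le y(0)+\int_0^t\big(\|u\|_{\A_\tau}^3-\|u\|_{\A_0}^3\big)\,dt'\le y(0)+C_u\int_0^t(y+y^3)\,dt'.
\]
Since $y(0)\to0$ as $\tau\to0$, this proves (i). Part (ii) follows from Gronwall's inequality, the algebra property, and $\||u|^2u\|_{H^1}\les\|u\|_\infty^2\|u\|_{H^1}$.
\end{proof}

To reach $s>0$, we must beat the factor $e^{CR^2}$ using frequencies that are only polynomially large. This is the purpose of the next lemma.

\begin{lemma}\label{LEM:slow}
Let $N\gg1$ and $M=N^{20}$. Let $\X=\X_1\oplus\X_2$ be a finite-dimensional complex normed space with contractive projections $P_1,P_2$. Let $A$ be a linear map preserving $\X_1$ and $\X_2$, with
\[
\|A|_{\X_1}\|\les M^2,\qquad \|(A|_{\X_2})^{-1}\|\le M^{-3},
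\]
and let $F$ be the cubic map associated with a trilinear map of norm $O(1)$. Then there is a polynomial map $\Theta:\X_1\to\X_2$, of size $O(N^{-48})$ on the ball $\|z\|\le N^4$, with the following property. If $z(t)$ stays in this ball and solves
\begin{equation}\label{slow}
\dt z=Az+P_1F(z+\Theta(z)),
\end{equation}
then $U=z+\Theta(z)$ satisfies $\|\dt U-AU-F(U)\|\les N^{12}2^{-N^9}$.
\end{lemma}

\begin{proof}
Starting from $\Theta_0=0$, define
\begin{gather*}
V_j=Az+P_1F(z+\Theta_j),\qquad W_j=P_2F(z+\Theta_j),\\
r_j=\Theta_j'V_j-A\Theta_j-W_j,\qquad \Theta_{j+1}=\Theta_j+A^{-1}r_j,
\end{gather*}
where the prime denotes the derivative in $z$. For $0\le j\le N^9$, let $B_j$ be the ball of radius $N^4(2-jN^{-9})$ and let $\eps_j=\sup_{B_j}\|r_j\|$. Then $\eps_0\les N^{12}$.

Suppose that $\eps_i\le2^{-i}\eps_0$ for $i\le j$. On $B_{j+1}$, Cauchy's estimate gives $\|(A^{-1}r_j)'\|\le N^5M^{-3}\eps_j$, as well as $\|\Theta_i\|\les N^{-48}$ and $\|\Theta_i'\|\le1$ for $i\le j+1$. From
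\[
r_{j+1}=(A^{-1}r_j)'V_{j+1}+\Theta_j'(V_{j+1}-V_j)-(W_{j+1}-W_j),
\]
we obtain $\eps_{j+1}\les(N^5M^{-3}\cdot M^2N^4+N^8M^{-3})\eps_j$. Hence $\eps_{j+1}\le\eps_j/2$. We take $\Theta=\Theta_j$ with $j=\lfloor N^9\rfloor$. Then $\dt U-AU-F(U)=r_j(z)$.
\end{proof}

We will apply this lemma by treating a function and its conjugate as independent unknowns. The iteration preserves the real subspace on which they are conjugate.

\subsection{A stable eigenfunction on $\T^9$}\label{SUBSEC:f}

From now on, $N\to\infty$ through the values
\begin{equation}\label{N}
N^2=2\nu,\qquad \nu=h^2+1\ \text{squarefree},\qquad h\ \text{a positive even integer}.
\end{equation}
There are infinitely many of these. Indeed, among the first $H$ even values of $h$, each odd prime $p\le2H+1$ excludes at most $2(Hp^{-2}+1)$, and larger primes exclude none. Note that $N^2\equiv2\pmod8$.

Let $X=\{\xi\in\Z^9:|\xi|=N\}$, so that $\#X\sim N^7$. Let $\Pi=P_X$, and let $\E\subset L^2(\T^9)$ be its range. By \cite[Theorem 2.7]{BD}, for every $\eps>0$,
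\begin{equation}\label{BD}
\|\phi\|_p\les_\eps N^{\frac72-\frac9p+\eps}\|\phi\|_2\qquad\text{for }\phi\in\E,\ p\ge\tfrac83.
\end{equation}
In particular,
\begin{equation}\label{BD2}
\|\phi\|_3^3\les N^{\frac32+\eps}\|\phi\|_2^3,\qquad \|\phi\|_4^4\les N^{5+\eps}\|\phi\|_2^4.
\end{equation}

\begin{proposition}\label{PROP:f}
For large $N$, there is a real-valued $f\in\E$ with $\|f\|_2=1$ such that
\[
\Pi(f^3)=Sf,\qquad S\sim N^5,\qquad \kappa:=\int f^3\sim N^{\frac32}.
\]
Moreover, for $\phi\in\E$,
\begin{equation}\label{gap}
\int f^2|\phi|^2\le
\begin{cases}
\frac13S\|\phi\|_2^2&\text{if }\phi\perp f,\\[2pt]
\frac3{10}S\|\phi\|_2^2&\text{if }\phi\perp f,\partial_1f,\dots,\partial_9f.
\end{cases}
\end{equation}
\end{proposition}

The function $f$ will be close to a multiple of $\sum_{\xi\in X}e_\xi$. We first study the model which describes this sum near rational points.

Let $\Gamma=(\Q/\Z)^9$, with counting measure. For $x\in\Gamma$, let $G(a/q,x)$ be the mean value of the periodic function $\xi\mapsto e(a|\xi|^2/q+\xi\cdot x)$ on $\Z^9$, and set
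\[
\fs_q(x)=\sum_{a\in(\Z/q\Z)^\times}e(-aN^2/q)\,G(a/q,x),\qquad \fs=\sum_{q\ge1}\fs_q.
\]
By the evaluation of Gauss sums, $|\fs_q(x)|\les q^{-7/2}\ind_{qx=0}$. Hence $|\fs(x)|\les(\ord x)^{-7/2}$. Let $\mu_\infty$ be the uniform probability measure on the unit sphere of $\R^9$, so that $|\ft\mu_\infty(z)|\les(1+|z|)^{-4}$. Define the real and even function
\[
\Phi(x,z)=\fs(x)\ft\mu_\infty(z)\qquad\text{on }\Gamma\times\R^9.
\]
Let $B_R=\{(x,z):\ord x\le R,\ |z|\le R\}$. The bounds above give, uniformly in $N$,
\begin{equation}\label{tail}
\|\Phi\|_3\les1,\qquad \int_{B_R^c}|\Phi|^3\les R^{-\frac12},\qquad |B_R|\les R^{19}.
\end{equation}
The eigenvalues of a nonnegative compact operator are denoted by $\lambda_1\ge\lambda_2\ge\cdots$.

\begin{lemma}\label{LEM:model}
\textup{(i)} The series $\fS(\xi)=\sum_{x\in\Gamma}\fs(x)^3e(-\xi\cdot x)$ is constant on $X$, and $\fS\sim1$ on $X\cup\{0\}$.

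\textup{(ii)} The operator on $L^2(\Gamma\times\R^9)$ with kernel $\Phi(g)\Phi(g-g')\Phi(g')$ is nonnegative, and satisfies $\lambda_1\sim1$ and $\lambda_{11}\le0.29\,\lambda_1$.
\end{lemma}

\begin{proof}
Write $\Gamma=\bigoplus_p\Gamma_p$, where $\Gamma_p$ is the $p$-primary part, which is dual to $\Z_p^9$. By the Chinese remainder theorem, $\fs(x)=\prod_p\ft\mu_p(x_p)$. Here $\ft\mu_p=\sum_{j\ge0}\fs_{p^j}$ is the Fourier transform of the positive measure
\[
\mu_p=\lim_{J\to\infty}p^J\,\ind_{\{|\xi|^2\equiv N^2\ (p^J)\}}\,d\xi .
\]
This measure is supported on $\Sigma_p=\{\xi\in\Z_p^9:|\xi|^2=N^2\}$ and is invariant under $O_9(\Z_p)$. Let $\fm_p$ be its total mass.

Set $E_p=\{0\}$ for odd $p$, $E_2=\{0,(\frac12,\dots,\frac12)\}$, and $n_p=\#E_p$. The characters in $E_p$ equal $1$ on $\Sigma_p$. For odd $p$, we have $|\fs_{p^j}|\le p^{-7j/2}\ind_{p^jx=0}$. For $p=2$, we have $\fs_1+\fs_2=\ind_{E_2}$ and $|\fs_{2^{j+1}}|\le2^{-7j/2}\ind_{2^jx=0}$ for $j\ge1$. Since $(1-2^{-7/2})^{-1}<1.1$, it follows that
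\begin{equation}\label{p1}
|\fm_p-1|\le1.1\,p^{-\frac72}<0.1,\qquad |\ft\mu_p(x)|\le1.1\,(\ord x)^{-\frac72}\quad\text{for }x\notin E_p.
\end{equation}
Every point of $\Sigma_p$ has a unit coordinate, because $p^2\nmid N^2$. A unit has at most $2n_p$ square roots modulo $p^J$. Hence each residue class modulo $p^j$, $j\ge1$, has $\mu_p$-measure at most $2n_pp^{-8j}$. By Plancherel's identity and the Cauchy--Schwarz inequality,
\begin{equation}\label{p2}
\sum_{p^jx=0}|\ft{\varphi\mu_p}(x)|^2\le2n_pp^j\|\varphi\|_{L^2(\mu_p)}^2 .
\end{equation}

(i) By \eqref{p1} and \eqref{p2} with $\varphi=1$,
\[
\sum_{x\notin E_p}|\ft\mu_p(x)|^3\le2.2\,n_p\fm_p\sum_{j\ge1}p^{-\frac{5j}2}\le0.48\,n_p\fm_p.
\]
For $\xi\in X\cup\{0\}$, the set $E_p$ contributes $n_p\fm_p^3\ge0.81\,n_p\fm_p$ to the Euler factor of $\fS(\xi)$ at $p$. Thus this factor is at least $\frac14$ and equals $1+O(p^{-5/2})$. This gives $\fS(\xi)\sim1$.

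For the constancy on $X$, it suffices to show that $O_9(\Z_p)$ is transitive on $\Sigma_p$. If $\xi,\zeta\in\Sigma_p$ and $\xi\cdot\zeta\not\equiv N^2\pmod p$, then the reflection in $\xi-\zeta$ is integral and exchanges $\xi$ and $\zeta$. Given $\xi,\xi'\in\Sigma_p$, we find one $\zeta$ which works for both. For odd $p$, \eqref{p1} shows that the proportion of $\zeta$ with $\xi\cdot\zeta\equiv N^2$ is at most $p^{-1}+1.3\,p^{-7/2}<\frac12$, so such a $\zeta$ exists. For $p=2$, each of $\xi,\xi'$ has both odd and even coordinates. Hence there are $i,j$ such that $\xi_i+\xi_j$ and $\xi'_i+\xi'_j$ are both odd. We take $\zeta=\be_i+\sqrt{N^2-1}\,\be_j$, using $N^2-1\equiv1\pmod8$.

(ii) Young's inequality gives the Hilbert--Schmidt bound
\begin{equation}\label{HS}
\|F_1(g)F_2(g-g')F_3(g')\|_{L^2_{g,g'}}\le\|F_1\|_3\|F_2\|_3\|F_3\|_3.
\end{equation}
In particular, $\lambda_1\les1$. For $p\le\infty$, define $A_p\varphi=\ft\mu_p\cdot\ft{\varphi\mu_p}$ for $\varphi\in L^2(\mu_p)$. The compression of our operator to $\bigoplus_{p\le P}\Gamma_p\times\R^9$ is
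\[
\Big(\prod_{p>P}\fm_p^3\Big)\,A_\infty A_\infty^*\otimes\bigotimes_{p\le P}A_pA_p^*,
\]
and these compressions converge in norm by \eqref{HS}. It therefore suffices to study each $A_p^*A_p$.

For $p<\infty$, the terms $x\in E_p$ give a rank one operator with eigenvalue $n_p\fm_p^3\ge0.72\,n_p$. By \eqref{p1} and \eqref{p2}, the other terms give a nonnegative operator of norm at most $2.42\,n_p\sum_{j\ge1}p^{-6j}\le0.04\,n_p$. Thus $\lambda_1\ge n_p\fm_p^3$ and $\lambda_2\le0.06\,\lambda_1$ for this factor.

The operator $A_\infty^*A_\infty$ has kernel $(\mu_\infty*\mu_\infty)(\xi-\xi')$, where
\begin{equation}\label{conv}
(\mu_\infty*\mu_\infty)(\xi)=c\,|\xi|^{-1}(4-|\xi|^2)_+^3 .
\end{equation}
By the Funk--Hecke formula, its eigenvalue on spherical harmonics of degree $l$ is a fixed positive multiple of $\int C_l\,d\varrho$. Here $C_l$ is the Gegenbauer polynomial normalized by $C_l(1)=1$, and $\varrho$ is the probability measure on $[-1,1]$ proportional to $(1-t)^{5/2}(1+t)^6dt$. This beta distribution has $\int t\,d\varrho=\frac13$ and $\int t^2d\varrho=\frac{13}{69}$. By Laplace's formula, $C_l(t)$ is the average of $(t+i\sqrt{1-t^2}\,\theta_1)^l$ over $\theta\in\mathbb S^7$. Hence $|C_l(t)|\le t^2+\frac18(1-t^2)$ for $l\ge2$. The normalized eigenvalues are therefore $1$ for $l=0$, $\frac13$ with multiplicity nine for $l=1$, and at most $\frac{20}{69}<0.29$ for $l\ge2$. Taking tensor products proves (ii).
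\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:f}]
Let $\K=c_0N^{-7}\sum_{\xi\in X}e_\xi$. For a suitable absolute constant $c_0>0$, the approximation formula of \cite[(3.1)--(3.4) and Proposition 4.1]{MSW} states that, uniformly in $y$,
\begin{equation}\label{MSW}
\K(y)=\sum_{q\ge1}\ \sum_{x\in q^{-1}\Z^9}\fs_q(x)\,\chi(q(y-x))\,\ft\mu_\infty(N(y-x))+O(N^{-\frac52}).
\end{equation}
Here $\chi$ is a fixed smooth cutoff which equals $1$ near the origin, and at most one $x$ contributes for each $q$.

Set $R=N^{1/100}$ and $\pi(x,z)=x+z/N$. The map $\pi$ is injective on $B_R$, and it preserves measure there if $\T^9$ carries the measure $N^9dy$. We claim that
\begin{equation}\label{major}
\K\circ\pi=\Phi+O(N^{-1})\qquad\text{on }B_R-B_R.
\end{equation}
Let $y=\pi(x_0,z)$ with $\ord x_0\le R^2$ and $|z|\le2R$. The terms $q>N^{1/2}$ contribute $O(N^{-5/4})$ to \eqref{MSW} and to $\fs$. For $q\le N^{1/2}$, the cutoff equals $1$ at $x=x_0$, while $N|y-x|\gtrsim N^{1/2}R^{-2}$ for $x\ne x_0$. This proves \eqref{major}.

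Outside $\pi(B_R)$, splitting \eqref{MSW} at $q=R$ gives $|\K|\les R^{-5/2}$. Also, \eqref{BD} gives $N^9\int|\K|^{8/3}\les N^\eps$. Hence
\begin{equation}\label{minor}
N^9\int_{\T^9\setminus\pi(B_R)}|\K|^3\les N^\eps R^{-\frac56}.
\end{equation}
By \eqref{tail}, \eqref{major}, and \eqref{minor}, there is $c>0$ such that, uniformly in $\xi\in\Z^9$,
\[
N^9\,\ft{\K^3}(\xi)=\fS(\xi)\,(\mu_\infty*\mu_\infty*\mu_\infty)(\xi/N)+O(N^{-c}).
\]
The triple convolution is radial and continuous, and by \eqref{conv} it is positive on the closed unit ball. Set $f_0=\K/\|\K\|_2$. Lemma \ref{LEM:model}\,(i) yields $S_0\sim N^5$ such that
\begin{equation}\label{f0}
\int f_0^3\sim N^{\frac32},\qquad \ft{f_0^3}(\xi)=S_0\ft{f_0}(\xi)\big(1+O(N^{-c})\big)\quad\text{for }\xi\in X.
\end{equation}

Consider $\mathcal T_0\phi=S_0^{-1}\Pi(f_0^2\phi)$ on $\E$. Its matrix in the basis $\{e_\xi\}$ is symmetric, has nonnegative entries, and has row sums $1+o(1)$. Thus $\lambda_1(\mathcal T_0)=1+o(1)$. Up to a scalar, $\mathcal T_0$ has the same nonzero eigenvalues as the operator with kernel $\K(y)\K(y-y')\K(y')$ on $L^2(N^9dy)$. Restrict this kernel to $\pi(B_R)\times\pi(B_R)$, and the kernel in Lemma \ref{LEM:model}\,(ii) to $B_R\times B_R$. By \eqref{HS}, \eqref{tail}, and \eqref{minor}, each restriction costs $o(1)$ in Hilbert--Schmidt norm. By \eqref{major}, the restricted kernels differ by $o(1)$ in that norm. Hence $\lambda_{11}(\mathcal T_0)\le0.29+o(1)$.

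The functions $\partial_jf_0$ are odd, mutually orthogonal, and of norm $\sim N$. By \eqref{f0}, we have $\|(\mathcal T_0-\frac13)\partial_jf_0\|_2=o(N)$. Since $\mathcal T_0$ preserves parity, its spectrum on even functions is contained in $[0,0.3]\cup\{1+o(1)\}$. Thus $(1-3\mathcal T_0)^{-1}$ is uniformly bounded on even functions. The equation $\Pi((f_0+\phi)^3)=S_0(f_0+\phi)$ reads
\[
\phi=S_0^{-1}(1-3\mathcal T_0)^{-1}\Pi\big(f_0^3-S_0f_0+3f_0\phi^2+\phi^3\big).
\]
By \eqref{f0} and \eqref{BD2} with $\eps<c$, the contraction principle gives a real even solution with $\|\phi\|_2\les N^{-c}$. Let $f=(f_0+\phi)/\|f_0+\phi\|_2$. Then $\Pi(f^3)=Sf$ with $S\sim S_0$, and $\kappa\sim N^{3/2}$ by \eqref{BD2}.

Finally, \eqref{BD2} shows that $\mathcal T=S^{-1}\Pi(f^2\,\cdot)$ satisfies $\|\mathcal T-\mathcal T_0\|=o(1)$. Hence $\lambda_{11}(\mathcal T)\le0.3$. Since $\mathcal Tf=f$ and $\mathcal T\partial_jf=\frac13\partial_jf$, and these ten functions are independent, \eqref{gap} follows.
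\end{proof}

\section{Proof of Theorem \ref{THM:1}}

The theorem follows from two propositions. Closures are taken in $C([0,T];H^s)$.

\begin{proposition}\label{PROP:1}
Let $d\ge10$. There is $s_1=s_1(d)>0$ such that the following holds for $0\le s<s_1$. If $\omega$ is a symbol, $j\in\Z^d$, $\Lambda>0$, and $\omega'=\omega+\s\Lambda\ind_{\{j\}}$, then $\Sol_{\omega'}\subset\cj{\Sol_\omega}$.
\end{proposition}

By an \emph{admissible system}, we mean a finite-dimensional equation
\begin{equation}\label{Gal}
i\dt u=\omega(D)u+\s P_Z(|u|^2u),\qquad u=P_Zu,
\end{equation}
where $Z\subset\Z^d$ is finite and $\omega:Z\to\R$ satisfies $\s(\omega(k)-|k|^2)\ge0$.

\begin{proposition}\label{PROP:2}
Let $d\ge2$ and $0\le s<\frac1{560}$. Every path of constant mass in $C([0,T];H^s)$ is a limit of solutions to admissible systems.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{THM:1}]
Let $s_0=\min(s_1,\frac1{560})$. It suffices to show that any solution $u$ to an admissible system belongs to $\cj\Sol$. Let $Z'=(Z-Z+Z)\setminus Z$. Extend $\omega$ to a symbol $\omega_\Lambda$ equal to $|k|^2+\s\Lambda$ on $Z'$ and to $|k|^2$ outside $Z\cup Z'$. Finitely many applications of Proposition \ref{PROP:1} give $\Sol_{\omega_\Lambda}\subset\cj\Sol$. As $\Lambda\to\infty$, the function
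\[
u-\s\,\omega_\Lambda(D)^{-1}P_{Z'}(|u|^2u)
\]
solves \eqref{NLSw}, with symbol $\omega_\Lambda$, up to an error $O(\Lambda^{-1})$. By Lemma \ref{LEM:stab}\,(ii) and interpolation, $u$ is a limit of elements of the sets $\Sol_{\omega_\Lambda}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR:2}]
Let $\{h_j\}$ be dense in $\{h\in C([0,T];H^s):h(0)=0\}$. For $u_0$ outside the compact set $-h_j([0,T])$, the path
\[
g_j[u_0](t)=\|u_0\|_2\,\frac{u_0+h_j(t)}{\|u_0+h_j(t)\|_2}
\]
depends continuously on $u_0$. Let $O_{j,m}$ consist of those $u_0$ outside this compact set for which, for some $n\ge m$, the solution with data $P_{\le n}u_0$ exists on $[0,T]$ and is at distance less than $\frac1m$ from $g_j[u_0]$. This set is open. It is dense by Theorem \ref{THM:1}, since the data there are trigonometric polynomials. For $u_0\in\bigcap_{j,m}O_{j,m}$, the paths $g_j[u_0]$ are dense among the paths of constant mass starting at $u_0$. The corollary follows.
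\end{proof}

\subsection{The resonant system}

In this subsection and the next, we work under the hypotheses of Proposition \ref{PROP:1}. A Galilean transformation replaces $\omega(k)$ by the symbol $\omega(k+j)-2j\cdot k-|j|^2$, so we may assume that $j=0$. Fix $v_*\in\Sol_{\omega'}$, and fix $\tau>0$ such that $v_*\in C([0,T];\A_\tau)$. Implicit constants may depend on $\omega$, $\Lambda$, and $v_*$. Powers of $N$ do not.

Let $N,\nu,h,f,S,\kappa$ be as in Subsection \ref{SUBSEC:f}, and take $\eps=\frac1{100}$ in \eqref{BD2}. Set $M=N^{20}$ and $q=\lfloor N^{7/5}\rfloor$, and define $\delta,Q>0$ by
\begin{equation}\label{param}
\delta=2q^2\sim N^{2.8},\qquad \kappa^2Q^2=\Lambda\delta,\qquad\text{so that}\quad Q\sim N^{-0.1}.
\end{equation}
The number $Q$ will be the mass of the perturbation. Let $r\in\{50(d+4),50(d+4)+1\}$ satisfy $(-1)^r=-\s$. Define integers by
\[
K_0+L_0\sqrt\nu=(h+\sqrt\nu)^r,\qquad K=qK_0,\qquad L=qL_0.
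\]
Then $L_0\sim N^{r-1}$, $K\sim NL$, and
\begin{equation}\label{Pell}
K^2=\nu L^2-\tfrac12\s\delta .
\end{equation}
We write $k=(k',k_d)\in\Z^{d-1}\times\Z$.

\begin{lemma}\label{LEM:J}
For large $N$, there is a linear map $J:\Z^9\to\Z^{d-1}$ with $|J\xi|=L|\xi|$ such that
\begin{equation}\label{dioph}
|k'\cdot J\xi+nKk_d|\ge M^3\qquad\text{for }0<|k|\le M,\ \xi\in X,\ n\in\{1,2\}.
\end{equation}
\end{lemma}

\begin{proof}
View $\Z^9$ as a subset of $\Z^{d-1}$. There are $\gtrsim L_0^{(d-3)/2}$ vectors $\rho\in\Z^{d-1}$ with $|\rho|^2=L_0$. For each of them, $J\xi=q(L_0\xi-2(\rho\cdot\xi)\rho)$ is $L$ times a reflection.

If $k'=0$, then \eqref{dioph} is clear. Fix $(k,\xi,n)$ with $k'\ne0$. If \eqref{dioph} fails, then the integer $(\rho\cdot k')(\rho\cdot\xi)$ takes one of $O(M^3)$ values. By the divisor bound, $\rho$ then lies in one of $M^3L_0^{o(1)}$ affine hyperplanes with normal $k'$ or $\xi$. Each of these contains at most $L_0^{(d-4)/2+o(1)}$ of our vectors. To see this, fix $d-4$ suitable coordinates and eliminate one more. What remains is an equation in two variables with positive definite quadratic part and coefficients of size $L_0^{O(1)}$, which has $L_0^{o(1)}$ solutions.

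In total, at most $M^{d+4}L_0^{(d-4)/2+o(1)}$ vectors are excluded. By the choice of $r$, this is $o(L_0^{(d-3)/2})$.
\end{proof}

We lift \eqref{NLSw} to functions of $(x,\theta,y)\in\T^d\times\T\times\T^9$, with frequencies $\zeta=(k,n,\xi)$. Set $\ell=(J\xi,nK)\in\Z^d$ and
\[
\mathcal R_te_\zeta=e^{-3iK^2nt}e_{k+\ell},\qquad \Omega(\zeta)=\omega(k+\ell)-3K^2n.
\]
The linear map $\mathcal R_t$ preserves products and conjugation. It sends solutions of
\begin{equation}\label{lift}
i\dt U=\Omega(D)U+\s|U|^2U
\end{equation}
to solutions of \eqref{NLSw}, and it does not increase errors in $\A_0$. We use the algebra norm
\[
\|U\|=\sum_\zeta e^{\tau|k|+(|n|+|\xi|)/N}|\ft U(\zeta)|
\]
and the box $\mathcal B=\{|k|,|n|,|\xi|\le M\}$. Since $|\ell|\ge L\gg M$ for $(n,\xi)\ne0$, the map $\zeta\mapsto k+\ell$ is injective on $\mathcal B$. By \eqref{Pell}, for $\zeta\in\mathcal B$ with $(n,\xi)\ne0$,
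\begin{equation}\label{Omega}
\Omega(\zeta)=L^2\big(|\xi|^2+\nu n(n-3)\big)+2k\cdot\ell+|k|^2-\tfrac12\s\delta\,n(n-3).
\end{equation}
The first term dominates unless it vanishes. It vanishes exactly when $n\in\{1,2\}$ and $\xi\in X$, or when $(n,\xi)=(3,0)$. Define
\[
\mathcal Z=\mathcal B\cap\Big(\{(k,0,0)\}\cup\{(0,n,\xi):n\in\{1,2\},\ \xi\in X\}\cup\{(k,3,0):k_d=0\}\Big).
\]
Then \eqref{Omega} and Lemma \ref{LEM:J} give
\begin{equation}\label{sep}
|\Omega|\les M^2\ \text{ on }\mathcal Z,\qquad |\Omega|\ge M^3\ \text{ on }\mathcal B\setminus\mathcal Z.
\end{equation}
A function with frequencies in $\mathcal Z$ has the form
\[
z=v(x)+w_1(y)e(\theta)+w_2(y)e(2\theta)+w_3(x)e(3\theta),
\]
where $w_1,w_2\in\E$ and $w_3$ does not depend on $x_d$. On the four components, $\Omega(D)$ acts as $\omega(D)$, $\s\delta$, $\s\delta$, and $|D|^2$, respectively.

The next lemma is the core of the argument. It shows that $w_1$ stays close to the orbit of $\sqrt Qf$, and that $w_2$ responds linearly to the mean of $v$.

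\begin{lemma}\label{LEM:res}
Let $T'\le T$, and suppose that $z=P_{\mathcal Z}z$ satisfies
\begin{equation}\label{res}
i\dt z=\Omega(D)z+\s P_{\mathcal Z}(|z|^2z)+O(N^{-40}),\qquad z(0)=v_*(0)+\sqrt Q\,f(y)e(\theta)
\end{equation}
on $[0,T']$, with the error measured in $\|\cdot\|$. Then, uniformly in $t$ and $T'$, as $N\to\infty$,
\[
\|v-v_*\|_{\A_\tau}=o(1),\qquad \|z-v\|_2\les\sqrt Q,\qquad \|z\|\les N^{\frac72}.
\]
\end{lemma}

\begin{proof}
Set $m_0=\|v\|_2^2$ and $m_n=\|w_n\|_2^2$. We also write
\[
a=\int v,\quad b=\int w_3,\quad c=\int vw_3,\quad G=\int w_1^2\cj{w_2},\quad G'=\int w_2^2\cj{w_1},\quad G''=\int w_1w_2,
\]
and $\mathcal P(\varphi_1,\varphi_2)=\int\big(\frac12|\varphi_1|^4+2|\varphi_1\varphi_2|^2+\frac12|\varphi_2|^4\big)$. Without the error term, \eqref{res} is the Hamiltonian system $\s i\dt z=\partial H/\partial\cj z$. Expanding $\frac12\|z^2\|_2^2$ in $\theta$, we find
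\begin{equation}\label{H}
\begin{split}
H={}&\delta(m_1+m_2)+\mathcal P(w_1,w_2)+2\Re\big(\cj aG+\cj bG'+2\cj cG''\big)\\
&+2(m_0+m_3)(m_1+m_2)+\s\langle\omega(D)v,v\rangle+\s\|Dw_3\|_2^2+\mathcal P(v,w_3).
\end{split}
\end{equation}
Up to errors $O(N^{-40})$, the equations are
\begin{align}
\s i\dt v&=\s\omega(D)v+P\big[(|v|^2+2|w_3|^2+2m_1+2m_2)v+G+2G''\cj{w_3}\big],\label{v}\\
\s i\dt w_3&=\s|D|^2w_3+P'\big[(2|v|^2+|w_3|^2+2m_1+2m_2)w_3+G'+2G''\cj v\big],\label{w3}\\
\s i\dt w_1&=\delta w_1+\Pi\big[(|w_1|^2+2|w_2|^2+2m_0+2m_3)w_1+2a\cj{w_1}w_2+\cj bw_2^2+2c\cj{w_2}\big],\label{w1}\\
\s i\dt w_2&=\delta w_2+\Pi\big[(2|w_1|^2+|w_2|^2+2m_0+2m_3)w_2+\cj aw_1^2+2bw_1\cj{w_2}+2c\cj{w_1}\big].\label{w2}
\end{align}
Here $P$ and $P'$ project onto the frequencies allowed for $v$ and $w_3$. The mass and the momentum in $\theta$ are conserved up to the error. Hence $\|z\|_2\les1$ and
\begin{equation}\label{Q}
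m_1+2m_2+3m_3=Q+O(N^{-40}).
\end{equation}

At each time, choose a translate $\wt f$ of $f$ which maximizes $|\langle w_1,\wt f\rangle|$, and write
\[
w_1=\alpha\wt f+\phi,\qquad w_2=\beta\wt f+\psi,\qquad \phi,\psi\perp\wt f.
\]
By maximality, $\Re(\cj\alpha\phi)\perp\partial_j\wt f$ for all $j$. The norm $\|\phi\|_2$ is continuous in time. We work on the maximal interval starting at $0$ on which
\begin{equation}\label{boot}
\|v-v_*\|_{\A_\tau}+\|w_3\|_{\A_\tau}\le1,\qquad SQ\|\phi\|_2^2+\delta(m_2+m_3)\le N^{0.1}.
\end{equation}
There we have $\|z\|\les N^{7/2}$ and $\|\partial H/\partial\cj z\|_2\les N^{12}$. Therefore
\begin{equation}\label{Hcons}
H(t)=H(0)+o(1)=\delta Q+\tfrac12SQ^2+O(1).
\end{equation}

\smallskip
\noindent$\bullet$ \textbf{Step 1: Stability of $w_1$.}
By \eqref{boot} and \eqref{Q}, we have $\|\phi\|_2\les N^{-2.4}$, $m_2\les N^{-2.7}$, and $|\alpha|^2=Q(1+o(1))$. We expand $\mathcal P$ using \eqref{BD2}. Since $\Pi(\wt f^3)=S\wt f$, we obtain
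\begin{align*}
\mathcal P(w_1,w_2)={}&\tfrac12S|\alpha|^4+\int\wt f^2\big(3(\Re\cj\alpha\phi)^2+(\Im\cj\alpha\phi)^2\big)+2|\alpha|^2\Big(S|\beta|^2+\int\wt f^2|\psi|^2\Big)\\
&+O\big(N^{5+\eps}(\|\phi\|_2^3+\|\phi\|_2m_2+m_2^2)\big).
\end{align*}
The last term is $o(1)$. By \eqref{gap}, together with $m_1=|\alpha|^2+\|\phi\|_2^2$ and $m_2=|\beta|^2+\|\psi\|_2^2$,
\begin{equation}\label{P}
\mathcal P(w_1,w_2)\le\tfrac12S(m_1+2m_2)^2-\tfrac1{10}S|\alpha|^2\big(\|\phi\|_2^2+\|\psi\|_2^2\big)+o(1).
\end{equation}
Set $\D=SQ(\|\phi\|_2^2+\|\psi\|_2^2)+\delta(m_2+m_3)$. By \eqref{BD2}, we have $G',G''=o(1)$ and
\begin{equation}\label{G}
G=\kappa\alpha^2\cj\beta+O\big(N^{\frac32+\eps}(\|\phi\|_2+\|\psi\|_2)\big).
\end{equation}
Since $\kappa Q\sim\sqrt\delta$ and $\sqrt{SQ}\sim N^{2.45}$, this gives $|G|\les\sqrt\D$. By \eqref{Q},
\[
\delta(m_1+m_2)=\delta Q-\delta(m_2+3m_3)+o(1).
\]
The second line of \eqref{H} is $O(1)$. Combining these facts with \eqref{Hcons} and \eqref{P}, we get $\D\les1+\sqrt\D$. Thus $\D\les1$, which improves the second bound in \eqref{boot}. We record that
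\begin{equation}\label{small}
\|\phi\|_2+\|\psi\|_2\les N^{-2.45},\quad \|w_2\|_2\les N^{-1.4},\quad \big||\alpha|^2-Q\big|\les N^{-2.8},\quad |G|\les1.
\end{equation}

\smallskip
\noindent$\bullet$ \textbf{Step 2: The response.} We claim that
\begin{equation}\label{weak}
\int_0^t(G-\Lambda a)\,dt'=o(1).
\end{equation}
By \eqref{small} and \eqref{BD2}, we have $\|\Pi(|w_1|^2w_1)-SQw_1\|_2\les N^{2.5}$. The other terms in the bracket in \eqref{w1} obey the same bound after projection. Hence, in $L^2$,
\begin{equation}\label{rot}
\s i\dt w_1=(\delta+SQ)w_1+O(N^{2.5}).
\end{equation}
Let $Y=\langle w_2,w_1\rangle$. We pair \eqref{w2} with $w_1$ and use $\langle|w_1|^2w_2,w_1\rangle=\langle w_2,\Pi(|w_1|^2w_1)\rangle$. Together with \eqref{rot}, \eqref{small}, and \eqref{BD2}, this gives
\begin{equation}\label{Y}
\s i\dt Y=SQ\,Y+\cj a\int|w_1|^2w_1+O(N^{1.1}).
\end{equation}
Since $\int w_1^2=\alpha^2+\int\phi^2$ does not vanish, it has a $C^1$ square root $\gamma(t)$ with $\gamma(0)=\sqrt Q$. We have $\gamma=\pm\alpha(1+o(1))$, and $\int|w_1|^2w_1=\kappa Q\alpha(1+o(1))$ by \eqref{BD2}. The ratio of these two quantities is continuous in time, so the sign is always $+$. By \eqref{rot},
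\[
\s i\dt\gamma=(\delta+SQ+o(\delta))\gamma.
\]
Now set $\Xi=\kappa\gamma\cj Y$. Since $Y=\beta\cj\alpha+\langle\psi,\phi\rangle$, it follows from \eqref{G} and \eqref{small} that $\Xi=G+o(1)=O(1)$. When we differentiate $\Xi$, the terms containing $SQ$ cancel. By \eqref{Y} and \eqref{param},
\[
\s i\dt\Xi=\delta\,\Xi-\kappa^2Q^2a+o(\delta)=\delta\big(G-\Lambda a+o(1)\big).
\]
Integrating and dividing by $\delta$ proves \eqref{weak}.

\smallskip
\noindent$\bullet$ \textbf{Step 3: Conclusion.}
Note that $\omega'(D)v=\omega(D)v+\s\Lambda a$. Set $\wt v=v+i\s\int_0^t(G-\Lambda a)\,dt'$. It differs from $v$ by a function of $t$ alone, of size $o(1)$. By \eqref{v},
\[
i\dt\wt v=\omega'(D)\wt v+\s P\big[(|\wt v|^2+2|w_3|^2)\wt v\big]+o(1)\qquad\text{in }\A_\tau.
\]
Gronwall's inequality applied to \eqref{w3} gives $\|w_3\|_{\A_\tau}=o(1)$. By compactness of $[0,T]$, we have $(1-P)(|v_*|^2v_*)\to0$ in $C([0,T];\A_\tau)$. A second application of Gronwall's inequality gives $\|\wt v-v_*\|_{\A_\tau}=o(1)$. This improves the first bound in \eqref{boot}. Hence \eqref{boot} holds on all of $[0,T']$, and the lemma follows, using \eqref{Q}.
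\end{proof}

\subsection{Proof of Proposition \ref{PROP:1}}

By \eqref{sep}, Lemma \ref{LEM:slow} applies to the projection of \eqref{lift} onto $\mathcal B$, with the splitting into $\mathcal Z$ and $\mathcal B\setminus\mathcal Z$. Let $z$ solve \eqref{slow} with the data in \eqref{res}. As long as $\|z\|\le N^4$, it satisfies \eqref{res}, since the error is $O(N^8\cdot N^{-48})$. By Lemma \ref{LEM:res}, $z$ therefore exists on $[0,T]$ and obeys the conclusions of that lemma there.

Let $U=z+\Theta(z)$. The weight in $\|\cdot\|$ exceeds $e^{M/N}$ outside $\mathcal B$, so
\[
\|(1-P_{\mathcal B})(|U|^2U)\|_{\A_0}\les N^{12}e^{-N^{19}}.
\]
Thus $\wt u=\mathcal R_tU$ solves \eqref{NLSw} with an error $O(e^{-cN^9})$ in $\A_0$, while $\|\wt u\|_{\A_0}\le N^4$. The frequencies of $\wt u$ are bounded by $N^{r+22}$. Lemma \ref{LEM:stab}\,(ii) and interpolation give $u\in\Sol_\omega$ with $\sup_t\|u-\wt u\|_{H^s}=o(1)$, for any $s<1$.

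Finally, $\mathcal R_tv=v$, and $\mathcal R_t$ is an $L^2$-isometry on functions with frequencies in $\mathcal B$. Hence
\[
\|\wt u-v_*\|_{H^s}\les\|v-v_*\|_{\A_\tau}+N^{(r+22)s}\|U-v\|_2\les o(1)+N^{(r+22)s-\frac1{20}}.
\]
This tends to zero if $s<\frac1{20(r+22)}$. Since $r\le50(d+4)+1$, the proposition follows.\qed

\subsection{Proof of Proposition \ref{PROP:2}}

We may assume that $g\ne0$. After truncating in frequency, mollifying in time, and normalizing the mass, we may also assume that $g$ is smooth in time and has frequencies in a finite set $Z_0$. Let $\eta\to0$. Implicit constants may depend on $g$.

\smallskip
\noindent$\bullet$ \textbf{Step 1: Steering with one auxiliary mode.} Set
\[
F=i\dt g-|D|^2g-\s P_{Z_0}(|g|^2g)-2\s\eta^2g.
\]
Since $g$ has constant mass, $\langle g,F\rangle$ is real. Define $b(t)=\eta e^{-i\vartheta(t)}$ and $c=F/b$, where
\[
\vartheta'=2\s(\|g\|_2^2+\eta^2)+\eta^{-2}\langle g,F\rangle,\qquad\vartheta(0)=0.
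\]
Then
\begin{equation}\label{control}
\begin{split}
i\dt g&=|D|^2g+\s P_{Z_0}(|g|^2g)+2\s\eta^2g+bc,\\
i\dt b&=2\s(\|g\|_2^2+\eta^2)b+\langle g,c\rangle.
\end{split}
\end{equation}
We have $\|c\|_2\les\eta^{-1}$ and $\|\dt c\|_2\les\eta^{-3}$. Extend $c$ to an even $2T$-periodic function of time, and take its Fej\'er mean of order $\lceil\eta^{-5}\rceil$. This gives
\[
\wt c=\sum_{l=1}^I\gamma_le^{i\nu_lt}e_{j_l},\qquad \sup_t\|c-\wt c\|_2\le\eta,
\]
with $\gamma_l\ne0$, $\nu_l\in\R$, $j_l\in Z_0$, $I\les\eta^{-5}$, and $\gamma_*:=\sum_l|\gamma_l|\les\eta^{-6}$.

\smallskip
\noindent$\bullet$ \textbf{Step 2: Steering with a potential of small integral.}
Let $n=\lceil\eta^{-16}\rceil$, so that $\gamma_*n^{-1/2}\les\eta^2$. The integers $a_m=m^2+3n^2m$, $0\le m\le n$, form a Sidon set: the sum $a_m+a_{m'}$ determines $\{m,m'\}$. Fix a positive integer $\lambda>4\max_{j\in Z_0}|j|$, and set
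\[
Z_1=\{\lambda(\be_1+a_m\be_2):1\le m\le n\},\qquad Z_2=Z_0\cup Z_1,\qquad \Psi=n^{-\frac12}\sum_{k\in Z_1}e_k.
\]
The function $\Psi$ plays the role of the auxiliary mode. Let $\omega(k)=|k|^2$ on $Z_0$ and $\omega=\s\Lambda_1$ on $Z_1$, where $\Lambda_1=\max_{Z_1}|k|^2$. Set $E=\s(\Lambda_1+2\gamma_*\sqrt n)$ and
\[
A_l(x)=\Big(\frac{|\gamma_l|}{2\sqrt n}\Big)^{\frac12}\Big(1+\s\frac{\gamma_l}{|\gamma_l|}e_{j_l-\lambda\be_1}(x)\Big)\,n^{-3}\sum_{0\le m<n^6}e(m\lambda x_2).
\]
Define $p_l\in\R$ by $2\pi p_l(j_l\cdot\be_1-\lambda)=\nu_l+E$, and let $V(t,x)=2\sum_l|A_l(x+tp_l\be_1)|^2$. Explicitly,
\begin{equation}\label{V}
\s V=2n^{-\frac12}\mathcal F(\lambda x_2)\Big(\s\gamma_*+\Re\big(e^{iEt}e_{-\lambda\be_1}\wt c\,\big)\Big),
\end{equation}
where $\mathcal F$ is the Fej\'er kernel with $\ft{\mathcal F}(m)=(1-|m|n^{-6})_+$.

We have $\ft{\mathcal F}=1+O(n^{-3})$ at all the points $\pm a_m$ and $a_m-a_{m'}$. Hence, with errors measured in $L^2$,
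\begin{align*}
\s P_{Z_2}(Vg)&=e^{-iEt}\langle g,\wt c\,\rangle\Psi+O(\eta),\\
\s P_{Z_2}(V\Psi)&=2\s\gamma_*\sqrt n\,\Psi+e^{iEt}\wt c+O(\eta).
\end{align*}
Let $u_1=g+e^{-iEt}b\Psi$. By the Sidon property and the choice of $\lambda$,
\[
P_{Z_2}(|u_1|^2u_1)=P_{Z_0}(|g|^2g)+2\eta^2g+\big(2\|g\|_2^2+(2-n^{-1})\eta^2\big)e^{-iEt}b\Psi.
\]
In view of \eqref{control}, $u_1$ solves
\begin{equation}\label{u2}
i\dt u=\omega(D)u+\s P_{Z_2}\big((|u|^2+V)u\big)
\end{equation}
with an error $O(\eta)$ in $L^2$. The linear part of \eqref{u2} is self-adjoint. The Sidon property gives $\|u\|_4\les\|u\|_2$ on the range of $P_{Z_2}$, so the cubic term is Lipschitz on bounded subsets of $L^2$, uniformly in $\eta$. Thus the solution $u_2$ to \eqref{u2} with $u_2(0)=u_1(0)$ satisfies
\begin{equation}\label{u2g}
\sup_t\|u_2-g\|_2\les\eta.
\end{equation}

\smallskip
\noindent$\bullet$ \textbf{Step 3: Generating the potential.}
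Let $W_l=2|u_2|^2+V-|A_l(x+tp_l\be_1)|^2$, which is real, and set
\begin{equation}\label{alpha}
\alpha_l(t,x)=A_l(x+tp_l\be_1)\exp\Big(-i\s\int_0^tW_l\big(t',x+(t-t')p_l\be_1\big)\,dt'\Big).
\end{equation}
Then $V=2\sum_l|\alpha_l|^2$, and
\begin{equation}\label{alpha2}
i\dt\alpha_l=-2\pi p_lD_1\alpha_l+\s\Big(2|u_2|^2+2\sum_{l'}|\alpha_{l'}|^2-|\alpha_l|^2\Big)\alpha_l.
\end{equation}
For small $\eta$, the number $R=n^7$ bounds the frequencies of $u_2$ and of each $A_l$, and it bounds $\|u_2\|_{\A_0}+\sum_l\|A_l\|_{\A_0}$. Hence $\|\alpha_l\|_{\A_{1/R}}\le e^{CR^2}$ by \eqref{alpha}. With $B=R^4$, it follows that
\begin{equation}\label{trunc}
\|\alpha_l-P_{\le B}\alpha_l\|_{\A_0}\le e^{-R^3/2}.
\end{equation}
Set $q_l=5Ba_l\be_1$ for $1\le l\le I$, noting that $I\le n$. Define
\[
Z=Z_2\cup\bigcup_l\{q_l+k:|k|\le B\},\qquad \omega(q_l+k)=\s\Lambda_2-2\pi p_lk_1,
\]
where $\Lambda_2$ is so large that the system \eqref{Gal} is admissible. Consider
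\[
u_3=u_2+e^{-i\s\Lambda_2t}\sum_le_{q_l}P_{\le B}\alpha_l.
\]
The set $\{0,q_1,\dots,q_I\}\subset5B\Z\be_1$ is a Sidon set. Therefore, for functions of this form, \eqref{Gal} is exactly the system consisting of \eqref{u2}, with $V=2\sum_l|\alpha_l|^2$, and of the truncation of \eqref{alpha2} to frequencies $|k|\le B$. By \eqref{trunc}, $u_3$ solves \eqref{Gal} with an error at most $e^{-R^3/3}$ in $L^2$.

Let $u$ be the solution to \eqref{Gal} with $u(0)=u_3(0)$. We have $\|u_3\|_\infty\le R+1$, and all frequencies in $Z$ are bounded by $R^5$. As long as $\|u-u_3\|_\infty\le1$, Gronwall's inequality gives $\|u-u_3\|_2\le e^{CR^2-R^3/3}$. By Bernstein's inequality, this bound persists on $[0,T]$.

Lastly, \eqref{V} gives $\|u_3-u_2\|_2^2\le\frac12\int V=\gamma_*n^{-1/2}\les\eta^2$. Together with \eqref{u2g}, this yields
\[
\sup_t\|u-g\|_{H^s}\les R^{5s}\eta\les\eta^{1-560s},
\]
which tends to zero. This completes the proof of Proposition \ref{PROP:2}, and hence of Theorem \ref{THM:1}.\qed

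\end{document}
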